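\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{numbered}{9pt}{4pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{~#3.}}
\theoremstyle{numbered}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The parity of the partition function and the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
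The partition function $p(n)$ is expected to be even and odd equally often, but neither parity is known to occur with positive upper density. We prove that for every $\alpha<\frac{1+\sqrt5}{4}=0.809\ldots$ and every large $X$ there is a $Y$ between $X$ and $X^5$ such that each parity occurs for more than $Y^\alpha$ of the $n\le Y$. In particular, this bound holds for a set of $Y$ of positive lower logarithmic density. The same is true for the Fourier coefficients of index $7$ modulo $8$ of the modular function $j$. The proof shows that a parity that is rare at one scale is frequent at a larger one. The two scales are linked by an identity in characteristic $2$ that writes the product of a theta series with a Frobenius power of the generating function as a short sum of Hecke translates of the latter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The number $p(n)$ of partitions of $n$ is determined by Euler's identity
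\[
\textstyle\sum_{n\ge0}p(n)q^n=\prod_{n\ge1}(1-q^n)^{-1},
\]
and its parity appears to behave like a sequence of coin tosses. More precisely, for $r\in\bZ/2\bZ$, set
\[
P_r(Y):=\#\{1\le n\le Y \mid p(n)\equiv r \bmod 2\}.
\]
On the basis of their computations, Parkin and Shanks predicted in \cite{PS67} that
\[
P_r(Y)\overset{?}{\sim} Y/2 .
\]
This is far out of reach, and progress is measured by lower bounds for $P_0(Y)$ and $P_1(Y)$.

Kolberg showed in \cite{Kol59} that both functions are unbounded. Bounds of the shape $Y^{1/2+o(1)}$ go back to Nicolas, Ruzsa, and S\'ark\"ozy \cite{NRS98}, and for a long time subsequent work concerned the factor $Y^{o(1)}$. For instance, Bella\"iche and Nicolas proved $P_0(Y)\gg \sqrt Y\log\log Y$ in \cite{BN16}, Bella\"iche, Green, and Soundararajan proved $P_1(Y)\gg\sqrt Y/\log\log Y$ in \cite{BGS18}, and the bound $P_1(Y)\gg\sqrt Y$ appears in the work of Ono and Swaminathan with an appendix by Zheng \cite{OS25}. The exponent $\frac12$ is the limit of any argument that also applies to unary theta series. Very recently, Wang improved the bounds for both parities in \cite{Wan26} by using Faber polynomials to produce a value of prescribed parity from each of many pairs of primes.

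In this article, we compare the parities of $p(n)$ in two ranges of very different sizes and show that a parity cannot be rare in both. The resulting exponent is half the golden ratio,
\[
\alpha_0:=\tfrac{1+\sqrt5}{4}=0.8090\ldots,\quad\text{the positive root of}\quad 4\alpha^2-2\alpha-1 .
\]

\begin{thm}[Theorem \ref{both} and Corollary \ref{density}]\label{main-p}
For an $\alpha<\alpha_0$ and every $X$ that is large in terms of $\alpha$, there is a $Y\in[X,X^5]$ with
\[
P_0(Y)>Y^\alpha\quad\text{and}\quad P_1(Y)>Y^\alpha .
\]
The set of $Y$ that satisfy these two inequalities has positive lower logarithmic density.
\end{thm}

The argument applies equally well to the modular function $j=\sum_{n\ge-1}c_j(n)q^n$. Its coefficients are even unless $n\equiv7\bmod8$, and their parity in this progression is as poorly understood as that of $p(n)$, see \cite{Zan15} and \cite{BGS18}.

\begin{thm}[Theorem \ref{both} and Corollary \ref{density}]\label{main-j}
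Theorem \ref{main-p} remains true with $P_r(Y)$ replaced by
\[
\#\{1\le n\le Y\mid n\equiv7\bmod 8\ \text{ and }\ c_j(n)\equiv r\bmod2\}.
\]
\end{thm}

To the best of our knowledge, no exponent this large was known unconditionally, even along a sequence of $Y$. We stress that, in contrast to the results reviewed above, we do not obtain our bound for \emph{every} large $Y$, and that the Parkin--Shanks conjecture remains open.

To describe the method in the case of $p(n)$, we set $q=x^3$ and work in $\bF_2(\!(x)\!)$, where
\[
\textstyle F:=\sum_{n\ge0}p(n)x^{24n-1}\quad\text{is the reduction of}\quad j^{1/3},\quad\text{and}\quad F^{-3}\quad\text{is that of the discriminant}\quad\Delta .
\]
For $m$ prime to $6$, the unique polynomial $\Phi_m$ in $F$ of the form $x^{-m}+O(x)$ is a Hecke translate of $F$, so its $n$-th coefficient is essentially the $mn$-th coefficient of $F$. This circle of ideas has been used for the parity problem before: see the congruences of Judge, Keith, and Zanello \cite{JKZ18}, the weight $0$ Hecke operators of Griffin and Ono \cite{GO24}, and, closest to our setting, \cite{Wan26}. We add the observation that for a power $M$ of $2$, a $b$ prime to $6$, and a series $h=\sum_{u\text{ odd}}h(u)q^u$ that is a polynomial in $\Delta$ of degree at most $M/3$,
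\begin{equation}\tag{$\star$}\label{star}
\textstyle h\cdot\Phi_b(x^M)=\sum_{3u<bM}h(u)\,\Phi_{bM-3u}.
\end{equation}
The coefficient of $x^n$ on the left involves the coefficients of $F$ of index up to about $bn/M$, whereas the one on the right involves those of index up to $bnM$. If $h$ is sparse, then there are few of either.

For the odd values, we take $b=1$ and let $h$ range over about $\sqrt M$ theta series of $\bQ(i)$, which Nicolas and Serre showed to be polynomials in $\Delta$ in \cite{NS12}. Each of them has density about $M^{-1/2}$. If $F$ has $R$ terms of degree at most $K$ and $M$ is slightly larger than $R^2$, then unique factorization in $\bZ[i]$ shows that there is almost no cancellation on the left side of \eqref{star}. The right side then supplies about $KR^3$ odd coefficients of index up to about $KR^4$. For the even values, we instead take $h=\Delta$ and let $b$ vary over primes, and we show that \eqref{star} would fail too often if nearly all the $p(n)$ were odd. Roughly speaking, the two arguments turn an exponent $\alpha$ at one scale into
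\[
\frac{1+3\alpha}{1+4\alpha}\qquad\text{and}\qquad\frac{1+2\alpha}{4\alpha},
\]
respectively, at a larger scale. Both of these decreasing functions have $\alpha_0$ as their positive fixed point. We prove \eqref{star} in \S\ref{faber}, analyze its left side in \S\ref{theta}, and treat the two parities in \S\ref{odd} and \S\ref{even}.

\begin{pp}[Notation and conventions]\label{conv}
We fix a $\rho\in\{1,3\}$ and set $D:=8\rho$. The case $\rho=3$ will give Theorem \ref{main-p} and the case $\rho=1$ will give Theorem \ref{main-j}. Every integer prime to $D$ has square $1$ modulo $D$. For $\tau$ in the upper half-plane, we set $x:=e^{2\pi i\tau/\rho}$ and $q:=x^\rho$, and we also treat these as formal variables. We let $E_4$ and $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$ be the usual modular forms of level $1$, so that $j=E_4^3/\Delta$, and recall that
\begin{equation}\label{jacobi}
\textstyle E_4\equiv1\bmod2\quad\text{and, by Jacobi's identity,}\quad\Delta\equiv\sum_{t>0\text{ odd}}q^{t^2}\bmod2 .
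\end{equation}
We also write $\Delta$ for its reduction modulo $2$. We let $\varphi$ be Euler's function. The \emph{divisor bound} is the fact that a nonzero element of $\bZ$ or of $\bZ[i]$ of absolute value at most $Y$ has $O_\eps(Y^\eps)$ divisors for every $\eps>0$. Implied constants, and the meaning of ``large,'' depend at most on the parameters $\alpha$ and $\eps$. The lower logarithmic density of a set $U\subset[1,\infty)$ is $\liminf_{Z\to\infty}\frac1{\log Z}\int_{U\cap[1,Z]}\frac{dY}{Y}$.
\end{pp}

\section{An identity for Faber polynomials in characteristic $2$}\label{faber}

The goal of this section is to prove \eqref{star} in Proposition \ref{identity}. We first realize the two generating series as reductions of modular functions and recall how Hecke operators act on these.

\begin{pp}[The series $F$]\label{series}
We consider the element $J$ of $x^{-1}+x\bZ[\![x]\!]$ given by
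\[
J:=j-744\quad\text{if}\quad\rho=1,\qquad\text{and}\qquad J:=j^{1/3}\quad\text{if}\quad\rho=3,
\]
and we let $F=\sum_Na(N)x^N\in\bF_2(\!(x)\!)$ be its reduction modulo $2$. By \eqref{jacobi},
\begin{equation}\label{F-Delta}
\textstyle F=x^{-1}\prod_{n\ge1}(1-x^{Dn})^{-3/\rho}\quad\text{and}\quad\Delta=F^{-\rho}.
\end{equation}
In particular, $a(N)=0$ unless $N\equiv-1\bmod D$. If $\rho=3$, then $a(24n-1)$ is the parity of $p(n)$, and if $\rho=1$, then $a(N)$ is the parity of $c_j(N)$. For $r\in\bF_2$, we set
\[
\cN_r(Y):=\#\{1\le N\le Y\mid N\equiv-1\bmod D\ \text{ and }\ a(N)=r\}.
\]
For $\rho=1$ this is the function in Theorem \ref{main-j}, and for $\rho=3$ we have $P_r(Y)\ge\cN_r(Y)$.
\end{pp}

\begin{pp}[Faber polynomials]
Since $F$ has a simple pole, an element of $\bF_2[F]$ is determined by its terms of degree $\le0$ in $x$, and these may be prescribed arbitrarily. Thus, for every $m\ge1$, there is a unique
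\[
\textstyle\Phi_m\in\bF_2[F]\quad\text{of the form}\quad\Phi_m=x^{-m}+\sum_{n\ge1}C(m,n)x^n .
\]
For instance, $\Phi_1=F$.
\end{pp}

The following formula is a classical instance of the replication identities of \cite{CN79}. We include its short proof.

\begin{lemma}\label{hecke}
For an $m\ge1$ prime to $D$ and an $n\ge1$, we have
\begin{equation}\label{C-formula}
\textstyle C(m,n)=\sum_{d\mid\gcd(m,n)}a(mn/d^2).
\end{equation}
In particular, $C(m,n)=0$ unless $mn\equiv-1\bmod D$, and $\Phi_m$ is divisible by $F$ in $\bF_2[F]$.
\end{lemma}

\begin{proof}
If $\rho=1$, then we set $\Gamma:=\SL_2(\bZ)$. If $\rho=3$, then we let $\Gamma\subset\SL_2(\bZ)$ be the preimage of the commutator subgroup of $\SL_2(\bF_3)$, which has index $3$ and contains $-1$. In both cases, $\Gamma$ has a single cusp, with local parameter $x$, and fixes $J$ (for $j^{1/3}$, see the transformation formulas in \cite[\S12.A]{Cox13}). Since $J$ has a simple pole at this cusp, every modular function for $\Gamma$ that is holomorphic on the upper half-plane is a polynomial in $J$.

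Since $\rho$ is prime to $m$, the set
\[
\cS:=\left\{\left(\begin{smallmatrix}d&\rho e\\0&m/d\end{smallmatrix}\right)\ \middle|\ d>0,\ \ d\mid m,\ \ 0\le e<m/d\right\}
\]
represents the orbits of $\SL_2(\bZ)$ acting on the left on the integral matrices of determinant $m$. For $s\in\cS$ and $\gamma\in\Gamma$, we write $s\gamma=\gamma's'$ with $\gamma'\in\SL_2(\bZ)$ and $s'\in\cS$, and we claim that $\gamma'\in\Gamma$. Indeed, if $\rho=3$, then $s$ and $s'$ are diagonal modulo $3$ with the same determinant, so $s'\equiv\pm s$ and $\gamma'\equiv\pm s\gamma s^{-1}\bmod3$, and the commutator subgroup of $\SL_2(\bF_3)$ is normal in $\GL_2(\bF_3)$.

Consequently, $\sum_{s\in\cS}J(s\tau)$ is fixed by $\Gamma$, and hence is a polynomial in $J$. Writing $J=\sum_N\tilde a(N)x^N$ and summing over $e$, we find that
\[
\sum_{s\in\cS}J(s\tau)=\sum_{d\mid m}\frac md\sum_{l\in\bZ}\tilde a(lm/d)\,x^{ld}=x^{-m}+\sum_{n\ge1}\Big(\sum_{d\mid\gcd(m,n)}\frac md\,\tilde a(mn/d^2)\Big)x^n .
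\]
This series has integral coefficients, so it lies in $\bZ[J]$ and reduces to $\Phi_m$. Since $m$ is odd, \eqref{C-formula} follows, and so does the vanishing statement because $d^2\equiv1\bmod D$. In particular, $\Phi_m$ involves only odd powers of $x$. The exponents that occur in $F^i$ have the parity of $i$, so $\Phi_m$ is a sum of odd powers of $F$.
\end{proof}

\begin{prop}\label{identity}
For a power $M\ge2$ of $2$, a $b\ge1$ prime to $D$, and a series $h=\sum_{u>0\text{ odd}}h(u)q^u$ in $\bF_2[\![q]\!]$ that is a polynomial in $\Delta$ of degree at most $M/\rho$, we have
\begin{equation}\label{key}
h\cdot\Phi_b(x^M)=\sum_{u>0\text{ odd},\ \rho u<bM}h(u)\,\Phi_{bM-\rho u},
\end{equation}
and every index $bM-\rho u$ in this sum is prime to $D$.
\end{prop}

\begin{proof}
In characteristic $2$ we have $\Phi_b(x^M)=\Phi_b^M$, and, by Lemma \ref{hecke}, this is divisible by $F^M$ in $\bF_2[F]$. By \eqref{F-Delta}, the series $h$ is a polynomial in $F^{-1}$ of degree at most $M$. Thus, both sides of \eqref{key} lie in $\bF_2[F]$, and it suffices to compare their terms of degree $\le0$. Since $\rho u\neq bM$ for odd $u$, on both sides these are the $h(u)x^{\rho u-bM}$ with $\rho u<bM$. Finally, $bM-\rho u$ is odd and, if $\rho=3$, it is congruent to the unit $bM$ modulo $3$.
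\end{proof}

\section{Products with theta series of $\bQ(i)$}\label{theta}

To apply Proposition \ref{identity} to the odd coefficients, we need many sparse polynomials in $\Delta$ of small degree. We exhibit them in Proposition \ref{degree} and then show in Proposition \ref{no-cancel} that there is little cancellation in their products with $F(x^M)$.

\begin{pp}[The series $\Theta_c$]
Every ideal of $\bZ[i]$ of odd norm has a unique generator in
\[
\cZ:=\{v+wi\in\bZ[i]\mid v>0\text{ is odd and }w\text{ is even}\}.
\]
For a power $\nu\ge2$ of $2$, we let $G_\nu$ be the quotient by $(\bZ/2\nu\bZ)^\times$ of the multiplicative group of those residues $v+wi$ modulo $2\nu$ for which $v$ is odd and $w$ is even. The class $[z]\in G_\nu$ of $z=v+wi$ amounts to the slope $w/v\in2\bZ/2\nu\bZ$, so $G_\nu$ has order $\nu$ and
\begin{equation}\label{same-class}
[z]=[z']\quad\text{if and only if}\quad\im(z\overline{z'})\equiv0\bmod2\nu .
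\end{equation}
The map $z\mapsto[z]$ is multiplicative on ideals of odd norm, satisfies $[\overline z]=[z]^{-1}$, and exhibits $G_\nu$ as a quotient of the ray class group of $\bQ(i)$ of modulus $2\nu$. For $c\in G_\nu$, we set
\[
\textstyle\Theta_c:=\sum_{z\in\cZ,\ [z]=c}q^{|z|^2}\in\bZ[\![q]\!],\quad\text{so that}\quad\Theta_c=\Theta_{c^{-1}} .
\]
Only odd powers of $q$ occur in $\Theta_c$.
\end{pp}

The reductions of these series were studied by Nicolas and Serre, and the next statement is in essence contained in \cite{NS12}. We prove it because the bound on the degree is crucial for us.

\begin{prop}\label{degree}
For a power $\nu\ge2$ of $2$ and a $c\in G_\nu$, the reduction of $\Theta_c$ modulo $2$ is a polynomial in $\Delta$ of degree at most $\nu^2+1$.
\end{prop}

\begin{proof}
The forms $\Delta^lE_4^{3(\nu^2+1-l)}$ with $1\le l\le\nu^2+1$ are a basis for the lattice of cuspforms of level $1$ and weight $12(\nu^2+1)$ with integral coefficients. By \eqref{jacobi}, this lattice reduces to the $\bF_2$-span $V$ of $\Delta,\dotsc,\Delta^{\nu^2+1}$. Thus, for an odd prime $\ell$, the space $V$ is stable under the Hecke operator at $\ell$, which agrees modulo $2$ with the operator
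\[
\textstyle T_\ell\colon\sum_uf(u)q^u\mapsto\sum_u(f(\ell u)+f(u/\ell))q^u\quad\text{on}\quad\bZ[\![q]\!],\quad\text{where }f(u/\ell):=0\text{ if }\ell\nmid u.
\]
The class $c_0:=[1+\nu i]$ has order $2$, and $[v+wi]=c_0$ if and only if $w$ is an odd multiple of $\nu$. Therefore,
\[
\textstyle\Theta_{c_0}=2g\quad\text{with}\quad g:=\sum_{v,\,t>0\text{ odd}}q^{v^2+\nu^2t^2},\quad\text{and \eqref{jacobi} gives}\quad g\equiv\Delta^{1+\nu^2}\bmod2 .
\]
Every ray class of $\bQ(i)$ contains a prime ideal of degree $1$ (see \cite[Chapter VII, Theorem 13.2]{Neu99}), so there is a $\pi\in\cZ$ of prime norm $\ell$ with $[\pi]=c_0c$. An ideal whose norm is divisible by $\ell$ is divisible by $\pi$ or by $\overline\pi$, and it is divisible by both if and only if it is divisible by $\ell$. Thus, inclusion--exclusion gives
\[
T_\ell\Theta_{c_0}=\Theta_{c_0[\pi]}+\Theta_{c_0[\pi]^{-1}}=\Theta_c+\Theta_{c^{-1}}=2\Theta_c\quad\text{in}\quad\bZ[\![q]\!].
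\]
It follows that $\Theta_c=T_\ell g$, so the reduction of $\Theta_c$ lies in $V$.
\end{proof}

The following count expresses that the exponents of a typical $\Theta_c$ have few repeated differences.

\begin{lemma}\label{collisions}
For a power $\nu\ge2$ of $2$, a $Y\ge\nu$, an $E\in\bQ$, and an $\eps>0$, the number of $(z,z')\in\cZ^2$ with
\[
z\ne z',\qquad[z]=[z'],\qquad|z|^2,\,|z'|^2\le Y,\qquad\text{and}\qquad|z|^2-|z'|^2=E
\]
is $O(Y^{1+\eps}/\nu)$.
\end{lemma}

\begin{proof}
Both $z$ and $z'$ have positive real part, so $z\neq\pm z'$ and
\[
(z-z')\overline{(z+z')}=E+2i\im(z\overline{z'})
\]
is a nonzero element of $\bZ[i]$ of absolute value at most $4Y$. By \eqref{same-class}, the integer $\im(z\overline{z'})$ is a multiple of $2\nu$ in $[-Y,Y]$, so there are $O(Y/\nu)$ possibilities for this element. Each of its factorizations into two factors arises from at most one pair $(z,z')$, so the divisor bound gives the claim.
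\end{proof}

From now on, we let $R(K):=1+\cN_1(K)$ be the number of terms of $F$ of degree at most $K$, including the term $x^{-1}$.

\begin{prop}\label{no-cancel}
For an $\eps>0$, a large $K$, a power $\nu$ of $2$ with
\begin{equation}\label{nu-range}
R(2K)K^\eps\le\nu\le K^2,
\end{equation}
and $M:=4\nu^2$, there are at least $\frac1{20}R(K)KM$ pairs $(c,n)$ with $c\in G_\nu$ and $1\le n\le2KM$ such that $x^n$ occurs in $\Theta_c\cdot F(x^M)\in\bF_2(\!(x)\!)$.
\end{prop}

\begin{proof}
By a \emph{representation} of $(c,n)$ we mean a pair $(k,z)\in\bZ\times\cZ$ with
\[
a(k)=1,\qquad[z]=c,\qquad\text{and}\qquad kM+\rho|z|^2=n .
\]
The coefficient of $x^n$ in $\Theta_c\cdot F(x^M)$ is the parity of the number of representations, so it suffices to find enough $(c,n)$ that have exactly one. For this, we consider the $(k,z)\in\bZ\times\cZ$ with
\begin{equation}\label{pairs}
a(k)=1,\qquad-1\le k\le K,\qquad\text{and}\qquad M<\rho|z|^2\le KM .
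\end{equation}
Each of them represents a pair $(c,n)$ with $1\le n\le2KM$. The number of eligible $z$ is $\frac{\pi}{8\rho}(K-1)M+O(\sqrt{KM})$, so there are at least $\frac1{10}R(K)KM$ pairs \eqref{pairs}.

Suppose that a pair \eqref{pairs} represents the same $(c,n)$ as some $(k',z')\neq(k,z)$. Then $-1\le k'\le2K$ and
\[
z\neq z',\qquad[z]=[z'],\qquad|z|^2,\,|z'|^2\le3KM,\qquad|z|^2-|z'|^2=(k'-k)M/\rho .
\]
There are at most $R(K)R(2K)$ choices for $(k,k')$, and for each of them we apply Lemma \ref{collisions} with $\eps/10$ in place of $\eps$. Since $KM\le4K^5$, the number of pairs \eqref{pairs} that admit such a $(k',z')$ is
\[
\ll R(K)R(2K)\cdot K^{\eps/2}\cdot KM/\nu\overset{\eqref{nu-range}}{\le}K^{-\eps/2}R(K)KM .
\]
For large $K$, at least $\frac1{20}R(K)KM$ pairs \eqref{pairs} remain, and each is the only representation of its $(c,n)$.
\end{proof}

\section{A lower bound for the number of odd coefficients}\label{odd}

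We now read off from the right side of \eqref{key} the terms that were found on its left side in \S\ref{theta}. The result is the following inequality between the numbers of odd coefficients at two scales.

\begin{prop}\label{odd-ineq}
For $\eps$, $K$, $\nu$, and $M$ as in Proposition \ref{no-cancel}, we have
\[
\textstyle\sum_{d\ge1}\cN_1(2KM^2/d^2)\gg R(K)K^{1-\eps}M .
\]
\end{prop}

\begin{proof}
Since $\nu\ge2$, we have $\nu^2+1\le M/\rho$. Thus, by Proposition \ref{degree}, we may apply Proposition \ref{identity} with $b=1$ to obtain
\[
\Theta_c\cdot F(x^M)=\sum_{z\in\cZ,\ [z]=c,\ \rho|z|^2<M}\Phi_{M-\rho|z|^2}\qquad\text{for every}\quad c\in G_\nu .
\]
Consequently, for each $(c,n)$ supplied by Proposition \ref{no-cancel}, there is a $z\in\cZ$ of class $c$ such that $m:=M-\rho|z|^2$ is positive, is prime to $D$, and satisfies $C(m,n)=1$. By \eqref{C-formula}, there is then a $d\mid\gcd(m,n)$ such that
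\[
N:=mn/d^2\quad\text{satisfies}\quad1\le N\le2KM^2/d^2\quad\text{and}\quad a(N)=1 .
\]
The sum in the statement counts such pairs $(d,N)$, so it suffices to show that each arises from $O(K^\eps)$ pairs $(c,n)$. Given $(d,N)$, the pair $(m,n)$ is determined by the divisor $m/d$ of $N$. Given $m$, the class $c$ is determined by the divisor $z$ of $(M-m)/\rho$ in $\bZ[i]$. All of these integers are at most $32K^9$, so we conclude by the divisor bound.
\end{proof}

\begin{thm}\label{odd-thm}
For an $\alpha<\alpha_0$ and a large $X$, there is a $Y\in[X,X^5]$ with $\cN_1(Y)>Y^\alpha$.
\end{thm}

\begin{proof}
We may assume that $\alpha>0.8$, so that
\begin{equation}\label{kappa}
\kappa:=1+2\alpha-4\alpha^2\quad\text{satisfies}\quad0<\kappa<\tfrac1{25},\quad\text{and we set}\quad\eps:=\kappa/8 .
\end{equation}
Suppose that $\cN_1(Y)\le Y^\alpha$ for all $Y\in[X,X^5]$.

We first note that there is a $K\in[X,X^{11/10}]$ with $R(2K)\le2^{12}R(K)$. Otherwise, with $I:=\lfloor\frac1{10}\log_2X\rfloor$, the choices $K=X,2X,\dotsc,2^IX$ would give $R(2^{I+1}X)>2^{12(I+1)}>X^{6/5}$, whereas trivially $R(2^{I+1}X)\le1+2X^{11/10}$. We fix such a $K$ and abbreviate $R:=R(K)$, so that $1\le R\le2K^\alpha$.

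The least power $\nu$ of $2$ with $\nu\ge R(2K)K^\eps$ satisfies \eqref{nu-range}. With $M:=4\nu^2$ and $Z:=2KM^2$, we have
\[
M\asymp R^2K^{2\eps}\quad\text{and}\quad Z\asymp R^4K^{1+4\eps}.
\]
Since $\frac{11}{10}(1+4\alpha+4\eps)<5$, we also have $Z\le X^5$. Thus, $\cN_1(Z/d^2)$ is at most $(Z/d^2)^\alpha$ if $Z/d^2\ge X$, and it is at most $\min(R,Z/d^2)$ otherwise. As $2\alpha>1$, summation over $d$ and Proposition \ref{odd-ineq} give
\[
R^3K\ll\sum_{d\ge1}\cN_1(Z/d^2)\ll Z^\alpha+\sqrt{RZ}\ll R^{4\alpha}K^{\alpha+4\eps}+R^{5/2}K^{1/2+2\eps}.
\]
We divide by $R^3K$ and use that $R^{4\alpha-3}\ll K^{\alpha(4\alpha-3)}$ to arrive at
\[
1\ll K^{4\alpha^2-2\alpha-1+4\eps}+K^{-1/2+2\eps}=K^{-\kappa/2}+K^{-1/2+2\eps}.
\]
Since $K\ge X$, this is false for large $X$.
\end{proof}

\section{A lower bound for the number of even coefficients}\label{even}

If almost all the $a(N)$ with $N\equiv-1\bmod D$ were odd, then a typical coefficient of \eqref{key} would only assert that the numbers of terms on its two sides have the same parity. For $h=\Delta$ these numbers are explicit, and Lemma \ref{parities} will show that their parities often differ. To remove the terms with $d>1$ from \eqref{C-formula}, we work with prime indices.

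\begin{pp}[Primes in short intervals]\label{primes}
We use two standard estimates for an interval $I\subset(X/9,X]$ of length $|I|\ge X^{3/4}$, where $X$ is large. Firstly, by the prime number theorem for a fixed progression in short intervals, which holds for every exponent greater than $\frac35$ (see, for instance, \cite{PPS84}),
\begin{equation}\label{PNT}
\#\{\text{primes }n\in I\text{ with }n\equiv n_0\bmod D\}\ge\frac{|I|}{2\varphi(D)\log X}\quad\text{for every }n_0\text{ prime to }D.
\end{equation}
Secondly, by the Brun--Titchmarsh inequality \cite[Theorem 2]{MV73}, for every modulus $Q<|I|$,
\begin{equation}\label{BT}
\#\{\text{primes }n\in I\text{ with }n\equiv n_0\bmod Q\}\le\frac{2|I|}{\varphi(Q)\log(|I|/Q)}\quad\text{for every }n_0\text{ prime to }Q.
\end{equation}
\end{pp}

\begin{lemma}\label{parities}
For a large $X$, a power $M$ of $2$ with $X^{3/10}\le M\le X^{2/5}$, and an $r\in\bF_2$, there are $\gg X/\log X$ primes $n\in(M^2,X]$ with $n\equiv\rho-M\bmod D$ for which
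\[
B(n):=\#\{t>0\text{ odd}\mid\rho t^2<n\ \text{ and }\ \rho t^2\equiv n+M\bmod DM\}\quad\text{has parity}\quad r.
\]
\end{lemma}

\begin{proof}
The class $\rho-M$ is prime to $D$. For $n$ in this class, $(n+M)/\rho$ is an integer that is $1$ modulo $8$, and the congruence in the definition of $B(n)$ reads $t^2\equiv(n+M)/\rho\bmod8M$. Its solutions form two distinct odd classes $\pm t_0$ modulo $4M$, so
\[
B(n)=\#\{t\in\bZ\mid t\equiv t_0\bmod4M\ \text{ and }\ |t|<\sqrt{n/\rho}\}.
\]
We set $\eta:=\frac1{48}$ and $L:=\frac1{6M}\sqrt{X/\rho}\gg X^{1/10}$ and, for integers $l\in[L,2L]$, consider the disjoint intervals
\[
I_l:=\big(\rho(2Ml)^2,\ \rho(2M(l+\eta))^2\big]\subset(X/9,X]\subset(M^2,X],\quad\text{of length}\quad|I_l|\asymp M\sqrt X\ge X^{4/5}.
\]
Every odd class modulo $4M$ has exactly $l$ elements in $(-2Ml,2Ml)$. Thus, for $n\in I_l$ in our class, we have $B(n)=l$ unless
\[
n\equiv\rho t^2-M\bmod DM\quad\text{for some odd}\quad t\in(2Ml,\,2M(l+\eta)].
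\]
These exceptions lie in at most $2\eta M$ classes modulo $DM$. Since $\varphi(DM)=M\varphi(D)$ and $|I_l|/(DM)\ge X^{1/3}$, the bound \eqref{BT} shows that the number of exceptional primes in $I_l$ is at most
\[
2\eta M\cdot\frac{6|I_l|}{M\varphi(D)\log X}=\frac{|I_l|}{4\varphi(D)\log X}.
\]
By \eqref{PNT}, there remain $\gg M\sqrt X/\log X$ primes $n\in I_l$ in our class with $B(n)=l$. We conclude by summing over the $\gg\sqrt X/M$ integers $l\in[L,2L]$ of parity $r$.
\end{proof}

\begin{prop}\label{even-ineq}
For a large $X$ and a power $M$ of $2$ with $X^{3/10}\le M\le X^{2/5}$, we have
\[
\cN_0(M^2X)+\sqrt X\,\cN_0(X)\gg\frac{MX}{(\log X)^2}.
\]
\end{prop}

\begin{proof}
We consider primes $b\in(M/2,M]$ with $b\equiv1\bmod D$ and primes $n\in(M^2,X]$ with $n\equiv\rho-M\bmod D$, and we let $t$ range over the positive odd integers. By \eqref{jacobi}, the coefficient of $x^n$ in \eqref{key} for $h=\Delta$ gives
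\begin{equation}\label{coefficient}
\sum_{\rho t^2<bM}C(bM-\rho t^2,n)=\sum_{k\ge1,\ \rho t^2+kM=n}C(b,k)\ +\ \#\{t\mid\rho t^2=n+bM\}\quad\text{in}\quad\bF_2 .
\end{equation}
The number $A(b)$ of terms on the left does not depend on $n$. Every index $m=bM-\rho t^2$ is smaller than the prime $n$ and is congruent to $M-\rho$ modulo $D$, so, by Lemma \ref{hecke},
\[
C(m,n)=a(mn)\quad\text{with}\quad mn\equiv-1\bmod D .
\]
By the same lemma, in the sum on the right we may restrict to $k\equiv-1\bmod D$, which leaves exactly $B(n)$ terms, and $C(b,k)=a(bk)$ whenever $b\nmid k$.

There are $\gg M/\log X$ choices for $b$, so, by Lemma \ref{parities}, there are $\gg MX/(\log X)^2$ pairs $(b,n)$ with $A(b)\not\equiv B(n)\bmod2$. For each such pair, \eqref{coefficient} forces at least one of the following:
\begin{enumerate}
\item[(i)] $n+bM=\rho t^2$ for some $t$;
\item[(ii)] $n=\rho t^2+kM$ for some $t$ and some $k\ge1$ divisible by $b$;
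\item[(iii)] $n=\rho t^2+kM$ for some $t$ and some $k\ge1$ with $bk\equiv-1\bmod D$ and $a(bk)=0$;
\item[(iv)] $a(mn)=0$ for some positive $m$ of the form $bM-\rho t^2$.
\end{enumerate}
We bound the number of pairs of each type. In the first three cases, $t\le\sqrt{2X}$, and $k\le X/M$ whenever $k$ appears. Thus, there are $O(M\sqrt X)$ pairs of type (i) and
\[
O\big(M\cdot(X/M^2)\cdot\sqrt X\big)=O(MX^{9/10})
\]
pairs of type (ii). In (iii), the integer $bk\le X$ is counted by $\cN_0(X)$. It has at most three prime factors greater than $M/2>X^{1/4}$, and $(b,k,t)$ determines $n$, so there are $O(\sqrt X\,\cN_0(X))$ pairs of this type.

In (iv), the integer $mn\le M^2X$ is counted by $\cN_0(M^2X)$. It determines $n$, which is its largest prime factor, and hence also $m$. Moreover, $0<t<M$ and $\rho t^2\equiv-m\bmod M$ with $m$ odd, which leaves at most four possibilities for $t$, and then $b=(m+\rho t^2)/M$. Thus, there are at most $4\,\cN_0(M^2X)$ pairs of type (iv). The types (i) and (ii) contribute $o(MX/(\log X)^2)$, so the claim follows.
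\end{proof}

\begin{thm}\label{even-thm}
For an $\alpha<\alpha_0$ and a large $X$, there is a $Y\in[X,X^2]$ with $\cN_0(Y)>Y^\alpha$.
\end{thm}

\begin{proof}
We again assume that $\alpha>0.8$ and define $\kappa$ and $\eps$ by \eqref{kappa}. The least power $M$ of $2$ with $M\ge X^{\alpha-1/2+\eps}$ lies in $[X^{3/10},X^{2/5}]$, so $M^2X\le X^2$. If $\cN_0(Y)\le Y^\alpha$ for both $Y=X$ and $Y=M^2X$, then Proposition \ref{even-ineq} gives
\[
X^{\alpha+1/2+\eps}/(\log X)^2\ll X^{2\alpha^2+2\eps}+X^{\alpha+1/2}.
\]
However, $2\alpha^2+2\eps=\alpha+\frac12-\frac\kappa4$, so this fails for large $X$.
\end{proof}

\section{A common bound for the two parities}

It remains to find a single $Y$ that works for both parities and to show that such $Y$ are frequent. By \S\ref{series}, this will complete the proofs of Theorems \ref{main-p} and \ref{main-j}.

\begin{thm}\label{both}
For an $\alpha<\alpha_0$ and a large $X$, there is a $Y\in[X,X^5]$ with
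\begin{equation}\label{min}
\min(\cN_0(Y),\cN_1(Y))>Y^\alpha .
\end{equation}
\end{thm}

\begin{proof}
The function $\cN_0-\cN_1$ takes integer values and has jumps of size $1$. If it vanishes at some $Y\in[X,X^5]$, then $\cN_0(Y)=\cN_1(Y)=\frac Y{2D}+O(1)$, and \eqref{min} holds. Otherwise, its sign is constant on $[X,X^5]$, so the minimum in \eqref{min} is attained by the same parity throughout this interval. We then apply Theorem \ref{odd-thm} or Theorem \ref{even-thm} to that parity.
\end{proof}

\begin{cor}\label{density}
For an $\alpha<\alpha_0$, the set of $Y$ that satisfy \eqref{min} has positive lower logarithmic density.
\end{cor}

\begin{proof}
We may assume that $\alpha>0.8$, and we fix an $\alpha'\in(\alpha,\alpha_0)$, so that $\alpha'/\alpha<\frac65$. For a large $Z$, Theorem \ref{both} supplies a $Y\in[Z^{1/6},Z^{5/6}]$ with $\min(\cN_0(Y),\cN_1(Y))>Y^{\alpha'}$. Since the $\cN_r$ are nondecreasing, \eqref{min} then holds on the whole interval $[Y,Y^{\alpha'/\alpha}]\subset[1,Z]$, whose logarithmic measure is at least $\frac16(\frac{\alpha'}\alpha-1)\log Z$.
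\end{proof}

\end{document}
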